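\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rk}{Remark}
\newcommand\R{\mathbb R}
\newcommand\g{\mathfrak g}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\fk{\mathfrak k}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fr{\mathfrak r}
\newcommand\fs{\mathfrak s}
\newcommand\fu{\mathfrak u}
\newcommand\fy{\mathfrak y}
\newcommand\fz{\mathfrak z}
\newcommand\gl{\mathfrak{gl}}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\p{\partial}
\newcommand\ot{\otimes}
\newcommand\vp{\varphi}
\newcommand\oo{\omega}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\dv{div}

\begin{document}

\title{$C^0$-rigidity of flat $G$-structures}
\author{Claude}
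\date{Autonomous unpublished manuscript}

\begin{abstract}
The Eliashberg--Gromov rigidity theorem is shown to hold for flat $G$-structures with $G$ in a wide class of real algebraic groups. This class contains all unipotent and all perfect groups, in arbitrary representations.
\end{abstract}

\maketitle

\section*{Introduction and main results}

Let $V$ be a finite-dimensional real vector space. Let $G\subset GL(V)$ be a real algebraic group, or an open subgroup of one, with Lie algebra $\g$. A smooth map $f$ from an open subset of $V$ to $V$ is a \emph{$G$-map} if $Df$ takes values in $G$. Such maps are the local automorphisms of the flat $G$-structure. We ask whether a diffeomorphism that is a uniform limit of $G$-maps must be a $G$-map. No bound on the derivatives is assumed.

The answer is classical for $GL(n,\mathbb C)$ and $SL(n,\R)$. For $Sp(2n,\R)$ it is the theorem of Eliashberg and Gromov \cite{El,G}. Analogues are known for contact structures \cite{MS} and Poisson structures \cite{J}. Related results for Cartan geometries are in \cite{FM,Er}, and sequences with bounded derivatives were studied in \cite{Bu}. For a general $G$ the module $V$ is reducible and the pseudogroup is infinite-dimensional. The equations $Df\in G$ then contain products of derivatives, none of which is known to be bounded. We know of no published answer in this generality, even for unipotent $G$.

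Fix a composition series $0=V_0\subset V_1\subset\dots\subset V_r=V$ of the $\g$-module $V$, with factors $X_j=V_j/V_{j-1}$. Let $\g_j\subset\gl(X_j)$ be the image of $\g$, and put
$$
\fk_j=\{b\in\g:\ bV\subset V_j,\ bV_{j-1}=0\}.
$$
The factor $X_j$ has \emph{type W} if the infinitesimal automorphisms of the structure induce all polynomial vector fields on it (see Section \ref{S1}). In this case $\g_j=\gl(X_j)$. Such a factor is \emph{free} if the image of $\fk_j$ in $\g_j$ contains $[\g_j,\g_j]$ (for $\dim X_j=1$: equals $\g_j$). It is \emph{faithful} if $\fk_jV\subset V_{j-1}$.

\begin{theorem}\label{T1}
Suppose that, for some composition series, every factor of type W is free or faithful. Let $G$-maps $f_k$ converge locally uniformly to a map $f$. If $f$ is differentiable at a point $p$ and $Df(p)$ is invertible, then $Df(p)\in G$.
\end{theorem}

Nothing is required of the other factors. They may carry volume-preserving or Hamiltonian pseudogroups, coupled to the rest of $V$ in any way. If $\g$ is traceless on every factor, then type W does not occur. This gives

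\begin{cor}\label{C1}
Suppose that $G$ is unipotent, or that $\g=[\g,\g]$, or more generally that $\g_j\neq\gl(X_j)$ for all $j$. Then the automorphism group of any flat $G$-structure on a manifold $M$ is closed in $\operatorname{Diff}(M)$ for the compact-open topology.
\end{cor}

\begin{rk}
We do not settle the case of a type W factor that is neither free nor faithful, and we know no counterexample there. Section \ref{S6} indicates where the proof stops.
\end{rk}

The proof factors $Df_k=N_kC_k$, where $C_k$ converges uniformly and $N_k$ lies in a unipotent normal subgroup. This subgroup is made smaller step by step along the flag. The columns of $C_k^{-1}$ turn out to have bounded divergence, so that $N_k$ converges weakly, as in compensated compactness \cite{Ba,Mu}. Moreover $N_k$ depends linearly on its parameters, except for one quadratic term for each volume-preserving or Hamiltonian factor. These terms are treated by an inequality of Korn type and by an estimate of the symplectic action.

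\section{Review of flat structures}\label{S1}

Until Section \ref{S6} the group $G$ is connected. Let $L$ be the graded Lie algebra of polynomial vector fields $Z$ on $V$ with $DZ\in\g$. The fields of $L$ tangent to $V_j$ induce a transitive graded Lie algebra $L_j$ of vector fields on $X_j$. Its linear part $\g_j$ is irreducible.

Call $X_j$ \emph{tame} if $\dim L_j<\infty$ or $\g_j$ commutes with a complex structure, and \emph{wild} otherwise. By Cartan's classification \cite{C,SS,KN}, for a wild factor $\g_j$ is one of the real algebras $\gl,\mathfrak{sl},\mathfrak{csp},\mathfrak{sp}$, and there are two possibilities:
\begin{itemize}
\item \emph{type W}: $L_j$ consists of all polynomial vector fields;
\item \emph{type S}: $\dim X_j\ge2$ and all fields of $L_j$ have constant divergence.
\end{itemize}
Type S includes the Hamiltonian algebras, and we regard $\mathfrak{sl}_2$ as symplectic. Put $\fs(X_j)=[\g_j,\g_j]$ if $\dim X_j\ge2$, and $\fs(X_j)=\g_j$ if $\dim X_j=1$. Any wild factor is called free if the image of $\fk_j$ contains $\fs(X_j)$.

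The kernel $U=\exp\fu$ of the action of $G$ on $\oplus X_j$ is the unipotent radical. Choose a Levi decomposition $G=U\rtimes R$, let $\fr$ be the Lie algebra of $R$, and choose an $R$-invariant splitting $V=\oplus X_j$. The projection $\gr:G\to R$ takes the block diagonal part. We identify $T_j=\oplus_{l>j}X_l$ with $V/V_j$. A \emph{$V_j$-leaf} is an affine subspace parallel to $V_j$.

Let $f$ be a $G$-map on a product of balls. When $j$ is fixed we write $X,T$ for $X_j,T_j$, with points $x,t$. The $T$-component $f_T$ of $f$ depends only on $t$. The $X$-component $\vp$ depends only on $(t,x)$. Put $\delta=\det D_x\vp$.

\begin{lem}\label{L1}
{\rm(T)} If $X_j$ is tame, then either $G$ preserves a complex structure on $X_j$, or every derivative $\p_v\vp(t,\cdot)$, $v\in V$, is a polynomial in $\vp(t,\cdot)$ of degree at most $d$. The number $d$ does not depend on $f$.

{\rm(W)} If $X_j$ is wild, then $\fr$ has an ideal $\fs_j$ that kills $T_j$ and maps isomorphically onto $\fs(X_j)$. For type S the function $\delta$ does not depend on $x$.
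\end{lem}

\begin{proof}
The field $Z=(\p_vf)\circ f^{-1}$ satisfies $DZ\in\g$, so the terms of its Taylor series at any point lie in $L$. If $\dim L_j<\infty$, its $X$-component is therefore a polynomial of bounded degree on each $V_j$-leaf. This gives (T).

Write a quadratic field of $L$ as a symmetric map $s:V\times V\to V$. For $x\in V_j$ the element $s(x,\cdot)\in\g$ has image in $V_j$, so its diagonal part kills $T_j$. For a wild factor some $s$ is nonzero on $X_j$. If $\dim X_j\ge2$, symmetry of $s$ shows that the operators $s(x,\cdot)$ are not all scalar on $X_j$. Hence the kernel of $\fr$ on $T_j$ contains the required ideal. Finally take $s=Df^{-1}D^2f$ at a point. Then $\p_x\log\delta$ is the trace of $s(x,\cdot)$ on $X_j$, which vanishes for type S.
\end{proof}

A wild factor is free exactly when $\fs_j$ can be chosen to kill $V_{j-1}$ as well, and then we choose it so.

The group will change during the proof, so we retain only these properties. A sequence of $G$-maps is \emph{admissible} if each factor is labelled tame, type S or type W so that the following hold:
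\begin{itemize}
\item the conclusions of Lemma \ref{L1} hold for the maps of the sequence;
\item $\g_j$ is one of the four algebras above for types S and W, and $\dim X_j\ge2$ for type S;
\item every factor of type W is free or faithful.
\end{itemize}
From now on the types refer to these labels.

\begin{prop}\label{P}
If an admissible sequence converges uniformly near $0$ to $A\in GL(V)$, then $A\in G$.
\end{prop}

We omit the index $k$ from the notation. A sequence of functions is \emph{null} if it tends to $0$ uniformly near the origin, and \emph{bounded} if it is uniformly bounded there. The neighborhood may be shrunk finitely many times. \emph{Test functions} have support in a fixed small neighborhood and $C^1$-norm at most a fixed constant. Composition with a fixed element of $G$ preserves admissibility.

We use two standard facts. First, a local diffeomorphism of a ball that is uniformly close to an affine isomorphism is injective on a smaller ball, because it is a covering of degree $\pm1$ there. This applies to $f_T$ and $\vp(t,\cdot)$. Second, a linear map that is a uniform limit of symplectic embeddings of a ball is symplectic. This is the Eliashberg--Gromov theorem, see \cite[\S2.2]{HZ}.

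\section{Convergence of the diagonal blocks}\label{S2}

For a tame factor let $\cH$ be the class of sequences $h(t,x)$ such that $h(t,\cdot)$ is harmonic (in the first case of (T)) or is a polynomial of degree at most $d$ in $\vp(t,\cdot)$ (in the second). It contains $1$ and the entries of $D\vp$, and it is a module over the functions of $t$. Subscripts will denote blocks of a matrix, so that $A_{XT}\in\Hom(T,X)$.

\begin{lem}\label{L2}
Let $h\in\cH$. If $\int h\rho\,dx$ is bounded (resp.\ tends to $0$), uniformly in $t$ and in test functions $\rho$, then $h$ and $D_xh$ are bounded (resp.\ null). In particular $D_x\vp-A_{XX}$ is null.
\end{lem}

\begin{proof}
In the harmonic case use the mean value property. In the other case write $h=P_t(\vp-A_{XT}t)$. Choose finitely many $\rho$ so that the numbers $\int P(A_{XX}x)\rho\,dx$ determine a polynomial $P$ of degree at most $d$. This remains true, with a uniform estimate, when $A_{XX}x$ is replaced by the nearby map $\vp-A_{XT}t$. So the coefficients of $P_t$ are bounded (resp.\ null). Integration by parts shows that this applies to $h=D_x\vp-A_{XX}$. The claim on $D_xh$ then follows from the chain rule.
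\end{proof}

\begin{lem}\label{L3}
Suppose that none of $X_1,\dots,X_{j-1}$ is free. If $X=X_j$ is not free, then $D_x\vp-A_{XX}$ is null. If it is free, then either $\fr$ contains $\gl(X)$ acting by zero on the other factors, or $\delta-\det A_{XX}$ is null.
\end{lem}

\begin{proof}
We use induction on $j$. By Lemma \ref{L2} we may assume $X$ wild. Let $R_j\subset R$ consist of the elements that are trivial on $T$ and, for type S, unimodular on $X$. Let $K$ be the kernel of $R_j\to GL(V_{j-1})$. This homomorphism is algebraic, so its image is closed and $K$ has finitely many components.

For $p,p_0$ in the same $V_j$-leaf, the element $g=\gr Df(p)\gr Df(p_0)^{-1}$ belongs to $R_j$. By induction it tends to $1$ on $V_{j-1}$, and hence in $R_j/K$.

If $X$ is not free, then $K$ is finite. For type S this holds because $\fs_j$ is simple, and for type W because $X$ is faithful. Since $g=1$ at $p=p_0$, continuity gives $g\to1$. Thus $D_x\vp=(1+\text{null})B(t)$, and integration against a bump function of $x$ gives $B(t)\to A_{XX}$.

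If $X$ is free and the first alternative fails, then $K$ is unimodular on $X$. So $\delta=(1+\text{null})\,\delta_0(t)$, and comparison of volumes gives $\delta_0(t)\to\det A_{XX}$.
\end{proof}

\section{Elimination of free factors}\label{S3}

We prove Proposition \ref{P} by induction on $\dim V$. This section treats the case when there is a free factor. Let $X=X_j$ be the first one, and put $W=V_{j-1}$, $V'=W\oplus T$. By Lemma \ref{L3} there are two cases:
\begin{itemize}
\item[(a)] $G$ contains $S=GL^+(X)$;
\item[(b)] $\dim X\ge2$, $G$ contains the group $S=SL(X)$ or $Sp(X,\oo)$ with Lie algebra $\fs(X)$, and $\delta$ converges uniformly.
\end{itemize}
In both cases $S$ is trivial on $V'$. Decomposing under $S$ we get
$$
\g=\g'\oplus\operatorname{Lie}(S)\oplus\fy,\qquad \fy\subset\Hom(T,X)\oplus\Hom(X,W).
$$
The connected group $G'$ of $\g'$ is open in an algebraic group. It consists of pairs $(B,c)$, where $B\in GL(V')$ and $c>0$ is a scalar acting on $X$. In case (a) we take $c=1$. The space $[\fy,\fy]$ lies in $\g'\cap\Hom(T,W)$, and $\fy+[\fy,\fy]$ is an ideal. Hence $Df=e^y\,(B,c)\,s$ with $y=y_T+y_X\in\fy$ and $s\in S$, where $y_T:T\to X$ and $y_X:X\to W$.

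Use $t'=f_T(t)$ as the coordinate on $T$, and let $w$ be the $W$-component of $f$. Then
\begin{equation}\label{blocks}
D_x\vp=cs,\quad D_{t'}\vp=y_T,\quad D_xw=y_XD_x\vp,\quad Df_{V'V'}=(1+\tfrac12y_Xy_T)B.
\end{equation}

If $S$ is not symplectic, then $\fy=(X\ot\alpha)\oplus(\nu\ot X^*)$ for some $\alpha\subset T^*$ and $\nu\subset W$, and $[\fy,\fy]=\nu\ot\alpha$. In this case we put $F=\alpha^\perp$ and $\kappa=0$.

If $S$ is symplectic, then $\fy$ is spanned by the elements $x\ot a+v\ot\oo(x,\cdot)$, where $x\in X$ and $(a,v)$ runs over a subspace $\Lambda\subset T^*\oplus W$. Let $\alpha$ be the projection of $\Lambda$ to $T^*$. Put $\nu=\Lambda\cap W$ and $F=(\Lambda\cap T^*)^\perp\subset T$. Choose a linear map $\kappa:\alpha\to W$ that vanishes on $\Lambda\cap T^*$ and satisfies $(a,\kappa a)\in\Lambda$. Then
\begin{equation}\label{yX}
y_X(e)\equiv\kappa\bigl(\oo(y_T\,\cdot\,,e)\bigr)\mod\nu .
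\end{equation}
Here $[\fy,\fy]$ is spanned by the elements $v\ot a'+v'\ot a$ with $(a,v),(a',v')\in\Lambda$. So it contains $\nu\ot\alpha$. It also contains $(\kappa\ot1)\Sigma$ for every $\Sigma\in\alpha\ot\alpha$ whose restriction to $F$ is symmetric.

By (\ref{blocks}), $A_{XT}\in X\ot\alpha$. Also $A_{XX}$ lies in the image of $G$ in $GL(X)$. This follows from preservation of orientation, convergence of $\delta$ and, for $Sp$ in dimension at least $4$, the Eliashberg--Gromov theorem. Composing $f$ on the right with an element of $G$, we may therefore assume that $\vp\to x$.

Let $S$ be symplectic. For $\tau\in F$ choose $\vartheta\in W^*$ with $\vartheta(\nu)=0$ and $\vartheta(\kappa a)=a(\tau)$. Let $H_\tau(t',x)$ be the restriction of $\vartheta(w)$ to $T\oplus X$ minus its value at $x=0$. By (\ref{blocks}) and (\ref{yX}),
$$
d_xH_\tau=\oo(\p_\tau\vp,d_x\vp),
$$
and $H_\tau$ converges to $\vartheta(A_{WX}x)$. Put $\bar x=\vp(0,\cdot)^{-1}(x)$. The maps
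$$
(\theta,\eta,x)\mapsto\bigl(\theta,\ \eta-H_\tau(\theta\tau,\bar x),\ \vp(\theta\tau,\bar x)\bigr)
$$
preserve the form $d\theta\wedge d\eta+\oo$ on $\R^2\times X$. So does their limit, whence $\vartheta A_{WX}=0$ and $H_\tau$ is null. Theorem \ref{TA} of the Appendix, applied on $T/\alpha^\perp$, now gives a null function $\sigma:T/\alpha^\perp\to\alpha$ with
\begin{equation}\label{sig}
\p_{\tau'}\sigma(\tau)-\p_\tau\sigma(\tau')=\oo(\p_\tau\vp,\p_{\tau'}\vp),\qquad\tau,\tau'\in F.
\end{equation}
If $S$ is not symplectic, put $\sigma=0$. In all cases $A_{WX}\in\nu\ot X^*\subset\fy$, since the functionals $\vartheta$ separate $(\nu+\kappa\alpha)/\nu$.

Define $f':V'\to V'$ as the $V'$-component of $f|_{x=0}$ minus $\kappa\sigma(t')$. Then $Df'=(1+h)B$, where
$$
h\equiv(\kappa\ot1)\Sigma\mod\nu\ot\alpha,\qquad
\Sigma(\tau,\tau')=\tfrac12\oo(\p_\tau\vp,\p_{\tau'}\vp)-\p_{\tau'}\sigma(\tau)
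$$
(simply $h\in\nu\ot\alpha$ if $S$ is not symplectic). By (\ref{sig}), $\Sigma$ is symmetric on $F$. Hence $h\in[\fy,\fy]$ and $(Df',c)\in G'$.

In case (a) we apply the induction hypothesis to $f'$. In case (b) we apply it to the maps $(z,v)\mapsto(c|_{x=0}\,z,f'(v))$ of $\R\oplus V'$, with the group of matrices $\bigl(\begin{smallmatrix}c&*\\0&B\end{smallmatrix}\bigr)$, $(B,c)\in G'$.

These sequences are admissible. The new line is tame. The other maps $\vp$ have only been restricted to $x=0$ and followed by translations depending on $t$. Free factors stay free. Faithful factors stay faithful, because an element of the new $\fk_l$, extended from $V'$ by zero on $X$, lies in the old $\fk_l$.

We conclude that $(A_{V'V'},1)\in G'$. Therefore $A=e^{A_{WX}}(A_{V'V'},1)\in G$.

\section{Filtration of the unipotent radical}\label{S4}

Now assume that no factor is free, so that all factors of type W are faithful. By Lemma \ref{L3}, $\gr Df\to\gr A$. Hence $\gr A\in R$, and we may assume $\gr A=1$. Define ideals of $\g$ by
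\begin{gather*}
\fu_j=\{b\in\fu:bV\subset V_j\},\qquad\fz_j=\{b\in\fu:bV_j=0\},\\
\fb_j=\begin{cases}\fu_j\cap\fz_j,&X_j\text{ tame},\\ \fu_j\cap\fz_{j-1},&X_j\text{ wild},\end{cases}\qquad
\fm_j=\fb_1+\dots+\fb_j,\qquad\fn_j=\fm_j+\fz_j.
\end{gather*}
We have $\fb_l\subset\fz_j$ for $l>j$, and $\fu_j\cap\fz_j\subset\fb_j$. It follows that $\fu=\fn_0\supset\fn_1\supset\cdots$ and
\begin{equation}\label{rel}
\fz_j\cdot\fu_j=0,\qquad\fn_l\cap\fu_j=\fm_j\quad(j\le l).
\end{equation}
We shall prove the following by induction on $i$.
\begin{itemize}
\item[$(P_i)$] After composing $f$ with a fixed element of $U$, we have $A=1$ on $V_i$, and $Df\to1$ uniformly in $G/\exp\fn_i$.
\end{itemize}
We know $(P_0)$, and $(P_r)$ gives $A\in G$. Fix $i\ge1$, assume $(P_{i-1})$ and put $\fn=\fn_{i-1}$. Note that $\fn\cap\fu_i=\fm_i$ if $X_i$ is wild.

Let $X=X_j$ be wild, with $j\le i$. The images of $\fb_j\subset\fu_j$ in $\Hom(T,X)$ are $\fs_j$-submodules. They therefore have the form $X\ot\alpha\subset X\ot\hat\alpha$, with $G$-invariant $\alpha\subset\hat\alpha\subset T^*$. For type W we have $\alpha=0$. Let $T_\alpha$ be the sum of those $X_l$, $l>j$, onto which $\alpha^\perp\cap V_l$ does not project. Then $T=\alpha^\perp\oplus T_\alpha$. The projection $\pi_j$ of $V$ onto $T_\alpha$ along $\alpha^\perp+V_j$ preserves the flag, and it acts on each factor as $0$ or $1$.

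For every $j$ choose an $R$-invariant complement $\fc_j$ to $\fu_{j-1}+\fn\cap\fu_j$ in $\fu_j$. For wild $X_j$ with $j\le i$, choose it with image $X\ot(\hat\alpha\cap T_\alpha^\perp)$. By $(P_{i-1})$ we can write
$$
Df=NC,\qquad N\in\exp\fn,\qquad C=e^{c_1}\cdots e^{c_r}\gr Df,
$$
with null $c_j\in\fc_j$. Thus $C-1$ is null. The induced factorization on $V/V_j$ is locally unique. So the $c_l$ with $l>j$, and the blocks $N_{TT}$ and $C_{TT}$, depend only on $t\in T_j$.

For a fixed $j\le i$ put $\psi=N_{XT}$ and $\gamma=C_{XT}C_{TT}^{-1}$. These are functions of $(t,x)$, and
\begin{equation}\label{psi}
D_t\vp\cdot C_{TT}^{-1}=\psi+\gamma.
\end{equation}
Between two points of a $V_j$-leaf, $\psi$ changes by an element of the image of $\fn\cap\fu_j$, and $\gamma$ by an element of the image of $\fc_j$. These images intersect trivially. Hence (\ref{psi}) shows:
\begin{equation}\label{tame}
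\text{if $X_j$ is tame, the entries of $\psi$ and $\gamma$ belong to }\cH.
\end{equation}

Choose $R$-invariant complements $\fb_j'\subset\fb_j$ to $\fm_{j-1}$ in $\fm_j$, and $\fz'\subset\fz_{i-1}$ to $\fm_{i-1}$ in $\fn$. Then there are unique $z\in\fz'$ and $b_j\in\fb_j'$ with
\begin{equation}\label{N}
N=e^ze^{b_{i-1}}\cdots e^{b_1}=e^z+\sum_{j<i}\bigl(b_j+\tfrac12b_j^2\bigr).
\end{equation}
The mixed products vanish by (\ref{rel}), and $b_j^3=0$. Moreover $b_j^2=0$ unless $X_j$ has type S.

If $X_j$ is wild, then $[\fs_j,\fu]\subset\fu_j$. So any $R$-invariant subspace of $\fu$ that meets $\fu_j$ trivially commutes with $\fs_j$, and has zero $XT$-block. It follows that $\psi\in X\ot\alpha$ and that $\gamma$ is the $XT$-block of $c_j$. For $j<i$ it also follows that $\psi$ is the $XT$-block of $b_j$. By (\ref{psi}),
\begin{equation}\label{wild}
\psi=D_t\vp\cdot C_{TT}^{-1}\pi_j,\qquad\gamma=D_t\vp\cdot C_{TT}^{-1}(1-\pi_j).
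\end{equation}

Let $\Delta$ be the product of the Jacobians $\delta$ of the factors $X_l$, $l\le i$, of type W. Then $\Delta\to1$. For $v\in V$ consider the vector field $Y_v=C^{-1}v$.

\begin{lem}\label{L4}
For $v\in V_i$, the field $Y_v$ is bounded and has bounded divergence with respect to the density $\Delta$.
\end{lem}

\begin{proof}
Fix $j\le i$, and let $e,\tau$ be the components of $v$ in $X,T$. The $X$-component of $Y_v$ is $Y^X=(D_x\vp)^{-1}(e-\gamma\tau)$. It suffices to bound $\dv_xY^X$, with the term $Y_v\log\delta$ added for type W.

For a tame factor this follows from (\ref{tame}) and Lemma \ref{L2}. For a wild one, (\ref{wild}) gives $\gamma\tau=\p_{\tau'}\vp$, where $\tau'=C_{TT}^{-1}(1-\pi_j)\tau$ depends only on $t$. The Piola identity gives
$$
\dv_x(\delta\,Y^X)=-\p_{\tau'}\delta .
$$
For type S it follows that $\dv_xY^X$ does not depend on $x$. As $Y^X$ is bounded, the divergence theorem on a fixed ball bounds this constant. For type W we have $\pi_j=0$, so $\tau'$ is the $T$-component of $Y_v$. The identity then reads $\dv_xY^X+Y_v\log\delta=0$.
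\end{proof}

Call a sequence $h$ \emph{$j$-negligible} if its integrals $\int h\rho\Delta$ over $V_j$-leaves tend to $0$, uniformly in the leaf and in the test function $\rho$. For $j=0$ this means null. By Fubini's theorem, $(j-1)$-negligible implies $j$-negligible. For $v\in V_j$ the field $Y_v$ is tangent to the $V_j$-leaves, so Lemma \ref{L4} gives, for $j\le i$:
\begin{equation}\label{neg}
\text{if $w$ is null and $v\in V_j$, then $Y_vw$ is $j$-negligible.}
\end{equation}

Suppose that $X=X_j$, $j\le i$, is not of type W. Let $\langle w\rangle=\int w\rho_0\Delta$ be the integral over $V_{j-1}$-leaves against a fixed bump function $\rho_0$ of mass one. We have seen that $\dv_xY^X$ is bounded. Integration by parts therefore gives
\begin{equation}\label{avg}
\langle Y_ew\rangle=d_x\langle w\rangle\bigl((D_x\vp)^{-1}e\bigr)+O(\sup|w|),\qquad e\in X.
\end{equation}
In particular $\langle1\rangle\to1$ and $d_x\langle1\rangle$ is bounded. In the same way, integration against $\Delta$ over $V_{j-1}$-leaves takes test functions to test functions of $x$. Hence:
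\begin{equation}\label{weak}
h(t,x)\text{ is $j$-negligible}\iff\textstyle\int h\rho\,dx\to0\text{ uniformly in $t$ and }\rho.
\end{equation}

\section{Investigation of the quadratic terms}\label{S5}

\begin{lem}\label{L5}
Let $j<i$ and let $X_j$ have type S. Then
$$
b_j^2\equiv Dw_j\cdot C^{-1}\pi_j+\epsilon_j\mod\fm_{j-1},
$$
where $w_j$ is a null $V$-valued function and $\epsilon_j$ is $j$-negligible.
\end{lem}

\begin{proof}
We use induction on $j$.

\emph{Step 1: the forms $Q_q$.} Let $q\in\End(V)^*$ vanish on $\fm_{j-1}$. If $m\in\fm_{j-1}$ and $b\in\fb_j$, then $bm=0$, and so $mb=[m,b]\in\fm_{j-1}$. Also $[\fb_j,\fb_j]\subset\fb_j\cap\fu_{j-1}\subset\fm_{j-1}$. Therefore $q(bb')$, for $b,b'\in\fb_j$, defines a symmetric bilinear form $Q_q$ on the space $X\ot\alpha$ of $XT$-blocks. We have $q(b_j^2)=Q_q(\psi,\psi)$.

The forms $Q_q$ make up an $\fs_j$-module, and $\fs_j$ is trivial on $\alpha$. The irreducible components $\cM$ of $X^*\ot X^*$ are absolutely irreducible and pairwise non-isomorphic. So this module is a sum of subspaces $\cM\ot P$, where $P$ is a symmetric or skew form on $\alpha$. We identify $\alpha^*$ with $T_\alpha$, so that the range of $P$ is a subspace of $T_\alpha$.

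\emph{Step 2: a potential for $\psi$.} Put $u=f-A$. On $V_j$ we have $N=(1+Du)C^{-1}$, while $z$, $b_j^2$ and the $b_l$ with $l>j$ vanish there. By (\ref{N}) and the induction hypothesis,
$$
b_j\equiv Du\cdot C^{-1}-\tfrac12\sum_{l<j}Dw_l\cdot C^{-1}\pi_l+\epsilon\mod\fm_{j-1}\quad\text{on }V_j.
$$
Here the sum is over the factors of type S, and $\epsilon$ is $(j-1)$-negligible.

Multiply on the right by an element $b'\in\fb_j$ with block $e\ot a$, and apply $q$. Modulo $\Hom(V,V_{j-1})$, each of $b'$ and $\pi_lb'$ is a fixed multiple of $e\ot a$. So by (\ref{neg}), $Q_q(\psi,e\ot a)-Y_eh$ is $(j-1)$-negligible for a null scalar function $h$ that does not depend on $e$. Apply (\ref{avg}) and divide by $\langle1\rangle$. We obtain that, for every summand $\cM\ot P$, every $\mu\in\cM$ and every $\tau$ in the range of $P$,
\begin{equation}\label{pot}
\mu(\psi\tau,d_x\vp)=d_x(\text{null})+\text{null}.
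\end{equation}

\emph{Step 3: nontrivial $\cM$.} Here $\cM$ is $S^2X^*$, or $\Lambda^2X^*$ with $\dim X\ge3$, or the primitive part of $\Lambda^2X^*$ with $\dim X\ge4$. In each case the covectors $\mu(e,\cdot)$, $\mu\in\cM$, span a space of dimension at least $2$ when $e\ne0$. Thus $e\mapsto(\xi\wedge\mu(e,\cdot))_{\mu}$ is injective for every $\xi\in X^*\setminus0$.

Fix $t$, use $\vp(t,\cdot)$ as the coordinate on $X$, and let $\chi$ be a cut-off function. By (\ref{pot}), each form $\mu(\chi\psi\tau,\cdot)$ is the differential of a compactly supported function, up to a null term. Plancherel's theorem gives $\|\chi\psi\tau\|_{L^2(X)}\to0$ uniformly in $t$. Now $(\mu\ot P)(\psi,\psi)$ is a combination of terms $\mu(\psi\tau,\psi\tau')$ with $\tau,\tau'$ in the range of $P$. So it is $j$-negligible.

If $\fs_j$ is not symplectic, this proves the lemma with $w_j=0$.

\emph{Step 4: $\cM=\R\oo$.} Let $\oo\ot P_q$ be the corresponding component of $Q_q$. Let $F\subset T_\alpha$ be the sum of the ranges of all the skew forms $P_q$. We claim that $\fn$, acting on $T$, maps $F$ into $\hat\alpha^\perp$.

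Since $\fn\subset\fm_j+\fz_j$, it suffices to consider $n\in\fz_j$. For $a\in\hat\alpha$ and $e\in X$ take $b\in\fu_j$ with block $e\ot a$. By (\ref{rel}), $bn=[b,n]\in\fu_j\cap\fz_j$. This element of $\fb_j$ has block $e\ot(a\circ n)$ and satisfies $bn\cdot\fb_j=0$. Hence $P_q(a\circ n,\cdot)=0$ for all $q$. This says that $a(nF)=0$, as claimed.

The map $\vp$ is a function of $x$ and of $t'=f_T(t)\bmod\hat\alpha^\perp$. Let $\tau\in F$. The field $Y_\tau$ has zero $X$-component by (\ref{wild}). Its $T$-component is $Df_T^{-1}N_{TT}\tau$, and $N_{TT}\tau\equiv\tau\bmod\hat\alpha^\perp$ by the claim. So $Y_\tau$ acts on functions of $(t',x)$ as the constant field $\p_\tau$, and $\psi\tau=\p_\tau\vp$.

Write $\vp=c\hat\vp$, where $\hat\vp(t',\cdot)$ is symplectic and $c=c(t')\to1$. The $x$-differential of $\oo(\p_\tau\vp,d_x\vp)$ is $\p_\tau(c^2)\,\oo$. By (\ref{pot}) and Stokes' theorem on a fixed disc, $\p_\tau c$ is null. Consequently the closed form $\oo(\p_\tau\hat\vp,d_x\hat\vp)$ also has the shape (\ref{pot}). It therefore equals $d_xH_\tau$ with $H_\tau$ null, and Theorem \ref{TA} applies to $\hat\vp$. Let $\sigma$ be the null function it provides.

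The function $\oo(\p_\tau\hat\vp,\hat\vp)$ is the derivative of $H_\tau$ along $(D_x\hat\vp)^{-1}\hat\vp$. This field is bounded and has divergence $\dim X$, so the function is $j$-negligible by (\ref{weak}). Expanding $\p_\tau(c\hat\vp)$, we get
\begin{equation}\label{om}
\oo(\psi\tau,\psi\tau')=Y_{\tau'}\bigl(c^2\sigma(\tau)\bigr)-Y_\tau\bigl(c^2\sigma(\tau')\bigr)+(j\text{-negligible}),\quad\tau,\tau'\in F.
\end{equation}

If $b,b'\in\fb_j$ and $b'$ has block $e'\ot a'$, then $bb'=(be')\ot a'$. Taking the $\oo$-component, we find a linear map $\kappa:\alpha\to V$, independent of $q$, with $P_q(a,a')=q(\kappa a\ot a')$. Extend a basis of $F$ to a basis $\tau_m$ of $T_\alpha$, and let $a^m$ be the dual basis of $\alpha$. Then $\pi_j=\sum\tau_m\ot a^m$, and $P_q(a^m,a^n)=0$ unless $\tau_m,\tau_n\in F$. Put
$$
w_j=2\sum_{\tau_m\in F}c^2\sigma(\tau_m)\,\kappa a^m .
$$
By (\ref{om}), up to a $j$-negligible term,
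$$
(\oo\ot P_q)(\psi,\psi)=\sum_{m,n}P_q(a^m,a^n)\,\oo(\psi\tau_m,\psi\tau_n)=q(Dw_j\cdot C^{-1}\pi_j).
$$
This holds for every $q$. Together with Step 3 it proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{T1} and examples}\label{S6}

We first prove $(P_i)$. Consider the restriction map
$$
\zeta:\fn\to\Hom(V_i,V)\big/\,\fm_{i-1}|_{V_i}.
$$
It kills $[\fn,\fn]$, because products of two elements of $\fz_{i-1}$ vanish on $V_i$. So $\zeta\circ\log$ is a homomorphism from $\exp\fn$ to a vector group, and its value on $N$ is $\zeta(z)$.

Put $a=(A-1)|_{V_i}$. We have $N=(A+Du)C^{-1}$. By (\ref{neg}), $N-1-a$ is $i$-negligible on $V_i$. By Lemma \ref{L5} and (\ref{neg}), each $b_j^2|_{V_i}$ is $i$-negligible modulo $\fm_{i-1}|_{V_i}$. Thus (\ref{N}) shows that
$$
\zeta(z)-a\quad\text{is $i$-negligible.}
$$

For $p,p_0$ in one $V_i$-leaf we have $N(p_0)^{-1}N(p)\in\exp(\fn\cap\fu_i)$. If $X_i$ is wild, then $\fn\cap\fu_i=\fm_i$, so $\zeta(z)$ is constant on the leaves modulo $\fm_i|_{V_i}$. If $X_i$ is tame, recall that $\zeta$ kills $\fn\cap\fu_{i-1}=\fm_{i-1}$. Hence the increment of $\zeta(z)$ along a leaf is a fixed linear function of the increment of $\psi$. By (\ref{tame}) its entries lie in $\cH$, and we can apply (\ref{weak}) and Lemma \ref{L2}.

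In both cases $\zeta(z)\to a$ uniformly modulo $\fm_i|_{V_i}$. Therefore $a=n|_{V_i}$ for some $n\in\fn$. Since $n$ kills $V_{i-1}$, we have $e^n=A$ on $V_i$. Replace $f$ by $e^{-n}f$. Then $A=1$ on $V_i$, the factor $C$ is unchanged, and $\zeta(\log N)\to0$ modulo $\fm_i|_{V_i}$. The kernel of $\zeta$ modulo $\fm_i|_{V_i}$ is $\fm_i+\fz_i=\fn_i$. So $Df\to1$ in $G/\exp\fn_i$. This proves $(P_i)$, and with it Proposition \ref{P}.

\medskip
\noindent{\bf Proof of Theorem \ref{T1}.}
Choose $\lambda_m\to0$, and then $k_m$ so large that the $G$-maps
$$
v\mapsto\lambda_m^{-1}\bigl(f_{k_m}(p+\lambda_mv)-f(p)\bigr)
$$
converge to $Df(p)$ uniformly on the unit ball. The derivative of each of them stays in one of the finitely many components of $G$. After passing to a subsequence and composing with a fixed element of $G$, we may assume this is the identity component. The sequence is admissible by Lemma \ref{L1}, and Proposition \ref{P} applies. \qed

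\medskip
Corollary \ref{C1} follows by working in flat charts.

\medskip
{\bf Example I.} Let $\mathcal A=\R[\varepsilon]/(\varepsilon^s)$ with $s\ge2$. Let $G$ be $SL(m,\mathcal A)$ acting on $\mathcal A^m$, $m\ge2$, or $Sp(2m,\mathcal A)$ acting on $\mathcal A^{2m}$. The factor $V/\varepsilon V$ has type S and is not free. Since $\g$ is perfect, Corollary \ref{C1} applies.

\medskip
{\bf Example II.} Let $V=Q\oplus\Lambda^sQ^*$ with $1\le s<\dim Q$. Let $G$ be the stabilizer of the vertical subspace $V_1=\Lambda^sQ^*$ and of the canonical multisymplectic form of $\Lambda^sT^*Q$, see \cite{RW}. The factor $V_1$ is tame. The factor $V/V_1$ has type W and is faithful. So Theorem \ref{T1} applies.

\medskip
The simplest pseudogroup not covered consists of the maps
$$
(t,x,y)\mapsto\bigl(t+t_0,\ \vp(t,x),\ y/\vp_x+w(t,x)\bigr).
$$
Its middle factor has type W and $\alpha\neq0$, and the proof of Lemma \ref{L4} fails there. The field $Y_v$ in the $x$-direction requires the density $\vp_x$, while the one in the $t$-direction requires the density $1$. This particular pseudogroup is closed because it preserves volume, but we have no general argument for such factors.

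\appendix
\section{Estimate of the action}

Let $(X,\oo)$ be a symplectic vector space, and let $F$ be a subspace of a vector space $E$.

\begin{theorem}\label{TA}
Let $\vp_k(t,\cdot)$, $t\in E$, be smooth families of local diffeomorphisms of $X$. Suppose that they converge uniformly near the origin to $x+\Lambda t$, with $\Lambda$ linear. Suppose that for $\tau\in F$
$$
\oo(\p_\tau\vp,d_x\vp)=d_xH_\tau\quad\text{with $H_\tau$ null.}
$$
Then there are smooth null functions $\sigma(\tau)$ of $(t,x)$, linear in $\tau\in F$, such that
$$
\p_{\tau'}\sigma(\tau)-\p_\tau\sigma(\tau')=\oo(\p_\tau\vp,\p_{\tau'}\vp).
$$
\end{theorem}

This is close in spirit to the uniqueness theorem for continuous Hamiltonians \cite{BS}. We use the action selector of Viterbo \cite{V} and Hofer--Zehnder \cite[Ch.~5]{HZ}.

For a compactly supported Hamiltonian $K$ on $[0,1]\times X$ put $\|K\|=\int_0^1(\max K_s-\min K_s)\,ds$. The actions of the fixed points of its time-one map form a compact nowhere dense set $\operatorname{Spec}K$. The selector is a number $\Gamma(K)\in\operatorname{Spec}K$ that satisfies $|\Gamma(K)-\Gamma(K')|\le\|K-K'\|$. Moreover $\Gamma(K)\neq0$ if $K\not\equiv0$ has a suitable fixed sign.

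\begin{proof}
Normalize $H_\tau(t,0)=0$. On the leaves parallel to $F$ consider the $1$-form $\sigma^0=-\frac12\oo(\vp,d_t\vp)|_{x=0}$. It satisfies the required equation at $x=0$.

Write $\vp_t=\vp(t,\cdot)$ and restrict $t$ to a small product of balls. There are fixed balls $B_1\Subset B_2\Subset B_3$ in $X$ such that, for large $k$, the map $\vp_t^{-1}$ is defined on $B_3$, $\vp_t(0)\in B_1$, and $\vp_t\vp_{t_0}^{-1}(B_1)\subset B_2$.

Let $t(s)$ be a loop of length $\ell$ in a leaf. Put $K_s=\chi\cdot H_{\dot t(s)}(t(s),\vp_{t(s)}^{-1}\,\cdot\,)$, where $\chi$ is supported in $B_3$ and equals $1$ on $B_2$. Then $\|K\|\le\varepsilon\ell$, where $\varepsilon=\varepsilon_k\to0$ and we may take $\varepsilon>0$. On $B_1$ the flow of $K$ is $\vp_{t(s)}\vp_{t(0)}^{-1}$. So its time-one map $\theta$ fixes $B_1$ pointwise, with a constant action $I$ there. Computing it on the orbit $\vp_{t(s)}(0)$, along which $K=0$, we get $I=\pm\oint\sigma^0$.

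Fix a $C^2$-small bump function $\beta$ in $B_1$ with a single nonzero critical value. Choose its sign so that $\Gamma(\lambda\beta)=\lambda a$ for $\lambda\in[0,1]$, where $a\ne0$. The flow of $\lambda\beta$ composed with that of $K$ has a Hamiltonian $K^\lambda$ with $\|K^\lambda-\lambda\beta\|=\|K\|$. Its time-one map is that of $\lambda\beta$ on $B_1$, and is $\theta$ elsewhere. Hence
$$
\operatorname{Spec}K^\lambda\subset\operatorname{Spec}K\cup\{I+\lambda a\},\qquad|\Gamma(K^\lambda)-\lambda a|\le\varepsilon\ell .
$$
If $2\varepsilon\ell<|a|$, the continuous function $\lambda\mapsto\Gamma(K^\lambda)$ is not constant. It then takes a value outside the nowhere dense set $\operatorname{Spec}K$. This value is $I+\lambda a$, and so $|I|\le\varepsilon\ell$.

A long loop can be cut into arcs of length at most $1$, with the ends joined to a base point by segments. After multiplying $\varepsilon$ by a constant, we thus have $|\oint\sigma^0|\le\varepsilon\ell$ for all loops in all leaves.

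On a given leaf let $h(t)$ be the infimum of $\varepsilon\cdot\text{length}-\int\sigma^0$ over the paths from the base point to $t$. It is finite by the loop estimate. It is Lipschitz, and $|dh+\sigma^0|\le\varepsilon$ almost everywhere. Mollifying, we get a smooth $h$ with $|dh+\sigma^0|<2\varepsilon$ on a slightly smaller closed ball. The same $h$ works on nearby leaves. A partition of unity that is constant along the leaves therefore gives a smooth $h$ for which $\sigma^1=dh+\sigma^0$ is null on $F$.

Finally put $\sigma(\tau)=\sigma^1(\tau)+H_\tau$. The required equation holds at $x=0$. The $x$-differentials of its two sides agree, by the hypothesis on $H_\tau$.
\end{proof}

\end{document}
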